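\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ThmABC}{Theorem}
\renewcommand{\theThmABC}{\Alph{ThmABC}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}

\renewcommand{\u}{\underline}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
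\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sW}{{}^sW}
\newcommand{\usW}{{}^s\u W}
\newcommand{\sFZ}{{}^s\mathfrak{Z}}
\newcommand{\dq}{/^{\mathbb L}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Disp}{Disp}
\DeclareMathOperator{\sDisp}{{}^sDisp}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\LT}{LT}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Win}{Win}

\begin{document}

\title{Sheared displays over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Hoff--Lau classification of $p$-divisible groups by sheared displays to $\pi$-divisible modules over the integers of any non-archimedean local field $E$. For every $E$ other than $\QQ_p$, no stackification is needed over any base ring. We also show that truncated sheared $(G,\mu)$-displays form smooth algebraic stacks for every $E$.
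\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be a non-archimedean local field of any characteristic, with ring of integers $\OOO$, uniformiser $\pi$, and residue field $\FF_q$, where $q=p^f$. Let $R$ be an $\OOO$-algebra in which $\pi$ is nilpotent. For $E=\QQ_p$, Hoff and Lau \cite{HL} classify $p$-divisible groups over $R$ by sheared displays. These are obtained by stackification from certain modules over the sheared Witt vectors of \cite{Dr3,La3,BMV}.

We prove this theorem for every $E$, and we find that $\QQ_p$ is the only local field for which the stackification is necessary. We then allow truncations and replace $\GL_h$ by a smooth affine group over $\OOO$. The resulting stacks are smooth and algebraic. This gives a version with coefficients of the algebraicity theorem of Gardner--Madapusi, a problem raised in \cite[\S1.2]{GM}.

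The results are Theorems \ref{Th:A}, \ref{Th:B} and \ref{Th:C} below. We begin with the objects that occur in them.

\subsection{Displays and $\pi$-divisible modules}

If $E$ has characteristic $0$, a \emph{$\pi$-divisible module} over $R$ is a $p$-divisible group with an action of $\OOO$ which induces the scalar action on the Lie algebra. If $E$ has characteristic $p$, it is a divisible local Anderson module in the sense of \cite[Definition 7.1]{HS} with the same condition on the Lie algebra. We write $\BT(R)$ for the category of $\pi$-divisible modules. The Tate module of $X\in\BT(R)$ is the sheaf $TX=\lim_nX[\pi^n]=\u\Hom_\OOO(E/\OOO,X)$.

For $p$-adic $E$, Ahsendorf--Cheng--Zink \cite{ACZ} classify the formal objects of $\BT(R)$ by nilpotent displays over the ramified Witt vectors $W(R)$. The nilpotence condition cannot be dropped. For example, the sum of $E/\OOO$ and a Lubin--Tate module has non-trivial deformations to $\FF_q[\epsilon]$, but its display has none.

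\subsection{Sheared ramified Witt vectors}

Call $R$ \emph{good} if $R_\red$ is perfect. Let $\hat W(R)\subseteq W(R)$ consist of the vectors with finitely many non-zero entries, all nilpotent. For good $R$ we put
\[
Q(R)=W(R)/\hat W(R),\quad Q^\perf(R)=\lim(Q(R),F),\quad
\sW(R)=W(R)\times_{Q(R)}Q^\perf(R).
\]
Good rings form a basis of the fpqc topology, and $\sW$ extends uniquely to a sheaf on all $R$. It carries a Frobenius $F$ and an injective modified Verschiebung $\tilde V$, whose image is $I=\ker(\sW(R)\to R)$. See \S\ref{Se:Witt}.

\subsection{Sheared displays}

A \emph{plain sheared display} over $R$ is a triple $M=(M_0,M_1,\phi)$ of the following kind. The $\sW(R)$-module $M_0$ is finite projective, and $M_1=IL_0\oplus L_1$ for some decomposition $M_0=L_0\oplus L_1$. The map $\phi\colon M_1\to M_0$ is $F$-linear, its image generates $M_0$, and $\phi(\tilde V(a)x)=a\phi(\tilde V(1)x)$. \emph{Sheared displays} are the objects of the associated fpqc stack $\sDisp$. A sheared display $M$ gives sheaves $\tilde M_1\subseteq\tilde M_0$ by base change.

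\begin{ThmABC}
\label{Th:A}
For every $E$ and every $R$ there is an equivalence of exact categories $\sFZ_R\colon\sDisp(R)\to\BT(R)$, compatible with base change, such that for $X=\sFZ_R(M)$ we have a natural exact sequence of fpqc sheaves
\begin{equation}
\label{Eq:Tate}
0\longrightarrow TX\longrightarrow\tilde M_1\xrightarrow{\;\phi-\id\;}\tilde M_0\longrightarrow0.
\end{equation}
The equivalence takes the duality of displays to Faltings duality. If $R$ is good, every sheared display over $R$ is plain.
\end{ThmABC}

The formal completion of $X$ is given by Zink's formula; see Proposition \ref{Pr:formal}.

\begin{ThmABC}
\label{Th:B}
Let $E\ne\QQ_p$. For every $R$, the homomorphism $\sW(R)\to R$ is surjective and every sheared display over $R$ is plain. For $E=\QQ_p$, both assertions fail over every imperfect field.
\end{ThmABC}

Thus for $E\ne\QQ_p$, all $\pi$-divisible modules over an arbitrary $R$ are classified by finite projective modules with structure over the single ring $\sW(R)$. No descent datum, connection or nilpotence condition occurs. The special role of $\QQ_p$ is visible in a short computation. If $\epsilon^2=0$, the Witt vector $[1+\epsilon]-1$ has entries $(q/\pi)^i\epsilon$, and these are eventually zero when $E\ne\QQ_p$.

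\subsection{Truncations and $G$-structure}
\label{Se:Intro-G}

Let $G$ be a smooth affine group scheme over $\OOO$. Let $\OOO'$ be a finite unramified extension of $\OOO$, and let $\mu\colon\GG_m\to G_{\OOO'}$ be a cocharacter whose weights on the Lie algebra are at most $1$. Let $r$ be the multiplicity of the weight $1$. For $1\le n\le\infty$ we define in \S\ref{Se:trunc} the fpqc stack $\sDisp_n^{G,\mu}$ of $n$-truncated sheared $(G,\mu)$-displays. The definition is modelled on Drinfeld's conjectural description of the stacks of \cite{GM}; see \cite{Dr2,Dr3}. It uses the derived quotient $\sW\dq\pi^n$, so at first it only gives a stack of $2$-groupoids.

\begin{ThmABC}
\label{Th:C}
Let $E$ be any non-archimedean local field, and let $1\le n<\infty$.
\begin{enumerate}
\item For each $m$, the restriction of $\sDisp_n^{G,\mu}$ to $\OOO'/\pi^m$-algebras is a smooth quasi-compact algebraic stack of relative dimension $0$ with affine diagonal.
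\item Its special fibre is a gerbe over the stack of $n$-truncated $(G,\mu)$-displays. The band is a commutative infinitesimal finite locally free group of order $q^{nr}$.
\item The morphisms $\sDisp_{n+1}^{G,\mu}\to\sDisp_n^{G,\mu}$ are smooth and surjective, and the limit of this tower is $\sDisp_\infty^{G,\mu}$.
\item If $E\ne\QQ_p$, then $\sDisp_\infty^{G,\mu}$ is a quotient of $G(\sW)$ already for the \'etale topology.
\end{enumerate}
\end{ThmABC}

For $G=\GL_h$, Theorem \ref{Th:A} identifies $\sDisp^{G,\mu}_\infty$ with the stack of $\pi$-divisible modules of height $h$ and of the dimension prescribed by $\mu$.

\subsection{Outline}

\begin{enumerate}
\item We establish the basic properties of $\sW$ in \S\ref{Se:Witt} and describe deformations of truncated windows in \S\ref{Se:frames}.
\item In \S\ref{Se:comparison} we map an auxiliary frame $\u B(R)$ to the frame of $\sW(R)$. The ring $B(R)$ is $R[[z]]$ in equal characteristic, and otherwise a finite extension of the $p$-typical sheared Witt vectors. For good $R$ the two frames have the same windows, because they agree over perfect rings and have the same deformation theory.
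\item Windows over $\u B(R)$ classify $\pi$-divisible modules, as a consequence of \cite{HL} and \cite{HS}. This gives Theorem \ref{Th:A}; see \S\ref{Se:equiv}.
\item For $p$-adic $E\ne\QQ_p$, the map $B\to\sW$ factors through the unsheared version of $B$, for which descent is effective. This gives Theorem \ref{Th:B}; see \S\ref{Se:plain}.
\item In \S\ref{Se:alg} we prove Theorem \ref{Th:C}, first modulo $\pi$ and then by lifting an atlas.
\end{enumerate}

\subsection{Relation with other work}

For $E=\QQ_p$, Theorem \ref{Th:A} is the theorem of \cite{HL}, and we use it as an input. For other $p$-adic $E$, the known classifications by ramified displays or windows cover formal modules \cite{ACZ}, and complete noetherian local rings with perfect residue field when $p$ is odd \cite{ACZ,Ch}. For such $E$ a $\pi$-divisible module has no multiplicative part, so it is also described by a $p$-typical display with $\OOO$-action, by \cite{Zi,La1} and duality. The content of Theorems \ref{Th:A} and \ref{Th:B} is the description by ramified Witt vectors, which is uniform in $E$. The passage from $p$-typical to ramified displays goes back to Drinfeld \cite{Dr1} and Ahsendorf, and $\u B$ is a sheared form of the Lubin--Tate frames of Mihatsch \cite{Mi}.

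Displays with $G$-structure were developed in \cite{BP,La2}. For $E=\QQ_p$, the prismatic analogues of Theorem \ref{Th:C} (1)--(3) are due to Gardner--Madapusi \cite[Theorem D]{GM} and Lau \cite{La3}, after conjectures of Drinfeld. We follow \cite{GM} in treating the special fibre first. Work of Gardner on a version with coefficients is announced in \cite{GM}, and Ito \cite{Ito} studies deformations of prismatic displays with coefficients. In equal characteristic, Theorem \ref{Th:comparison} turns our stacks into quotients of truncated loop groups, of the kind familiar from truncated shtukas \cite{VW}. The main case of Theorem \ref{Th:C} is therefore that of $p$-adic fields.

We do not compare $\sDisp_n^{G,\mu}$ with prismatic stacks. For finite $n$ we also do not compare it with the truncated strict modules of Faltings \cite{Fa}.

\subsection{Notation}

Base rings are $\OOO$-algebras in which $\pi$ is nilpotent, unless stated otherwise. For fpqc sheafification we fix a suitable bound on their cardinality. We write $\Fr$ for the $q$-th power map. The subscript $\ZZ_p$ refers to the constructions for $(\OOO,\pi)=(\ZZ_p,p)$.

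\section{Sheared ramified Witt vectors}
\label{Se:Witt}

This section carries the elementary theory of \cite{Dr3,BMV} and \cite[\S2]{HL} over to the ramified case.

\subsection{Ramified Witt vectors}

The $\OOO$-algebra $W(R)$ of \cite[\S1]{Dr1} has ghost components $w_n(x)=\sum_i\pi^ix_i^{q^{n-i}}$. Its operators $F$ and $V$ are $\OOO$-linear and satisfy $FV=\pi$ and $xV(y)=V(F(x)y)$. If $\pi R=0$, then $F=W(\Fr)$ and $VF=\pi$. For a nil ideal $\Fa$ put $\hat W(\Fa)=W(\Fa)\cap\hat W(R)$. Since the Witt polynomials are isobaric, this is an ideal stable under $F$ and $V$. As a functor of the non-unital algebra $\Fa$, it is exact and commutes with filtered colimits.

Call an ideal $\Fa$, or the surjection $R\to R/\Fa$, \emph{small} if $\Fa^2=\pi\Fa=0$. Every surjection with nilpotent kernel is a composition of small ones. For small $\Fa$ we have
\begin{equation}
\label{Eq:small}
W(\Fa)=\prod_iV^i[\Fa],\qquad\hat W(\Fa)=\bigoplus_iV^i[\Fa],
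\end{equation}
and $W(R)$ acts on $V^i[\Fa]\cong\Fa$ through $w_i$. In particular, $W(\Fa)$ has square zero and is killed by $F$.

Put $\xi=\pi-[\pi]$. Then $\xi=V(u_0)$, where $u_0\in W(\OOO)$ is the unit with $w_n(u_0)=1-\pi^{q^{n+1}-1}$. Let $\tilde V(x)=V(u_0x)$. We have
\[
\tilde VF=\xi,\qquad F\tilde V=F(\xi)=\pi-[\pi^q].
\]
Hence $\tilde VF=F\tilde V=\pi$ on $Q(R)$, and $\tilde V$ acts on $Q^\perf(R)$ and $\sW(R)$.

\subsection{Good rings}

Let $R$ be good. By definition there is an exact sequence
\begin{equation}
\label{Eq:basic}
0\to\hat W(R)\to\sW(R)\to Q^\perf(R)\to0.
\end{equation}

\begin{Prop}
\label{Pr:basic}
\leavevmode
\begin{enumerate}
\item For a nilpotent ideal $\Fa$ we have $\sW(R/\Fa)=\sW(R)/\hat W(\Fa)$.
\item The ring $Q^\perf(R)$ is $\pi$-torsion free, and $Q^\perf(R)/\pi=R_\red$.
\item The sequence $0\to\sW(R)\xrightarrow{\tilde V}\sW(R)\to R\to0$ is exact.
\item The ring $\sW(R)$ is derived $\pi$-complete, and $I=\tilde V\sW(R)$ is nilpotent modulo $\pi$.
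\end{enumerate}
\end{Prop}

\begin{proof}
For small $\Fa$, the kernel of the surjection $Q(R)\to Q(R/\Fa)$ is killed by $F$. So $Q^\perf(R)=Q^\perf(R/\Fa)$ for all nilpotent $\Fa$, and (1) follows.

On $Q(R)$ the map $\tilde V$ is injective with cokernel $R_\red$. Hence $\tilde V$ is injective on $Q^\perf(R)$, and its image is the kernel of $Q^\perf(R)\to R_\red$. We show that the last map is surjective, by the argument of \cite[\S2.3]{HL}. We may assume that $\pi R=0$. Given $a_0\in R$, choose $a_i\in R$ with $a_{i+1}^q\equiv a_i$ modulo $\Nil(R)$. The entries of $F[a_{i+1}]-[a_i]$ are nilpotent, so this vector is congruent modulo $\hat W(R)$ to some $y_i\in V^{i+1}W(R)$. The vectors $[a_i]+\sum_{j\ge0}F^j(y_{i+j})$ then define an element of $Q^\perf(R)$ above $a_0$. Since $F$ is bijective on $Q^\perf(R)$ and $\tilde VF=\pi$, we get (2). Applying the snake lemma to $\tilde V$ on \eqref{Eq:basic} gives (3).

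For (4), note that $\sW(R)$ is the limit of the rings $W(R)\times_{Q(R),F^m}Q(R)$. The map $x\mapsto(F^mx,\bar x)$ from $W(R)$ to the $m$-th ring has the same kernel and cokernel as $F^m$ on $\hat W(R)$. The cokernel is killed by $\pi^m$. The kernel is killed by a power of $\pi$, because $\xi$ kills $\ker F$ and $[\pi]$ is nilpotent. As $W(R)=\lim W_n(R)$ is derived $\pi$-complete, so are these rings and their limit. Finally, $\tilde V(x)\tilde V(y)=\xi\tilde V(xy)$, and $\xi$ is nilpotent modulo $\pi$.
\end{proof}

\subsection{Flat cohomology}

Adjoining compatible $p$-power roots of all elements of a ring gives a good faithfully flat algebra, and tensor products of good algebras are good. For $E=\QQ_p$ the next result is due to Bhatt--Mathew--Vologodsky; see \cite[\S10.1]{HL}.

\begin{Prop}
\label{Pr:acyclic}
For a faithfully flat homomorphism $R\to S$ of good rings, the augmented \v Cech complexes of $\hat W$ and of $\sW$ are exact.
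\end{Prop}

\begin{proof}
Let $S^\bullet$ be the \v Cech nerve and $N=\Nil(R)$. The augmented complex $\hat W(N\otimes_RS^\bullet)$ is exact. Indeed, exactness of $\hat W$ and a colimit argument reduce this to small $N$, where \eqref{Eq:small} and flat descent apply. Hence for $i>0$,
\begin{equation}
\label{Eq:Cech}
\check H^i(S/R,\hat W)=\check H^i((S/NS)/R_\red,\hat W).
\end{equation}
The functor $\hat W$ is an fpqc sheaf. Let $i>0$, and assume that $H^j(-,\hat W)$ vanishes on good rings for $0<j<i$. By the \v Cech spectral sequence, $H^i(R,\hat W)$ is then the union of its subgroups $\check H^i(S/R,\hat W)$. If $R$ is perfect, $\Fr^m\colon S\to S$ is a refinement of the covering, where the target is an $R$-algebra via $\Fr^m$. It kills any given cocycle for large $m$. So $H^i(R,\hat W)$ and its subgroups vanish for perfect $R$. By \eqref{Eq:Cech} they vanish for all good $R$.

The complex for $\sW$ is derived $\pi$-complete, so we can test its exactness after derived reduction modulo $\pi$. By \eqref{Eq:basic} and Proposition \ref{Pr:basic} (2), it remains to treat the functor $R\mapsto R_\red$. On good rings this is the colimit of $R/\pi$ along $\Fr$, and flat descent applies.
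\end{proof}

So $\sW$ extends uniquely to an fpqc sheaf on all base rings, and it has no higher cohomology on good rings. For general $R$, Proposition \ref{Pr:basic} (4) remains true and the sequence in (3) remains left exact. For $E=\QQ_p$ we recover the sheaf of \cite{HL}.

\section{Frames and windows}
\label{Se:frames}

We collect the formalism of windows, with and without $G$-structure, and compute their deformations.

\subsection{Frames}

A \emph{frame} $\u A$ consists of an $\OOO$-algebra $A$, an ideal $I$, an $\OOO$-algebra endomorphism $\sigma$, a $\sigma$-linear map $\dot\sigma\colon I\to A$, and an element $\xi\in I$ with $\dot\sigma(\xi)=1$. Put $d=\sigma(\xi)$. Computing $\dot\sigma(\xi a)$ in two ways gives $\sigma=d\dot\sigma$ on $I$. Homomorphisms of frames preserve all the data. A frame is \emph{Henselian} if $A$ is Henselian along $I+\pi A$.

Taking $\sigma=F$ and $\dot\sigma=\tilde V^{-1}$ gives Henselian frames $\usW(R)\to\u W(R)$. The second one is also defined for $\pi$-adically complete $R$.

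\subsection{Windows}

A \emph{pair} over $\u A$ is a finite projective $A$-module $M_0$ with a submodule $M_1$ such that $M_1=IL_0\oplus L_1$ for some decomposition $M_0=L_0\oplus L_1$. If $\u A$ is Henselian, this just means that $M_0/M_1$ is a projective $A/I$-module. Let $M^\sigma$ be the quotient of $A\otimes_{\sigma,A}M_1$ by the relations
\begin{equation}
\label{Eq:relations}
1\otimes ax=\dot\sigma(a)\otimes\xi x\qquad(a\in I,\ x\in M_0).
\end{equation}
A decomposition identifies $M^\sigma$ with $\sigma^*L_0\oplus\sigma^*L_1$.

A \emph{window} is a pair together with an isomorphism $M^\sigma\to M_0$. We write $\phi\colon M_1\to M_0$ for the induced $\sigma$-linear map. Windows form an exact category $\Win(\u A)$, in which exactness is tested on $M_0$ and $M_1$. Windows over $\usW(R)$ are the plain sheared displays. A window is \emph{free} if $L_0$ and $L_1$ can be chosen free. Let $\mathbf 1=(A,A,\sigma)$, so that $\Hom(\mathbf 1,M)=\ker(\phi-\id)$.

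The dual window $M^t$ has $M_0^t=M_0^\vee$ and $M_1^t=\{v\mid v(M_1)\subseteq I\}$, and its map $\phi^t$ is determined by $\phi^t(v)(\phi x)=\dot\sigma(v(x))$. Thus $\mathbf 1^t=(A,I,\dot\sigma)$ and
\begin{equation}
\label{Eq:dual}
\Hom(\mathbf 1,M^t)=\Hom(M,\mathbf 1^t).
\end{equation}

\begin{Lemma}
\label{Le:summand}
Every window is a direct summand of a free window.
\end{Lemma}

\begin{proof}
Choose $L_i'$ such that $L_i\oplus L_i'$ is finite free. Put $L'=L_0'\oplus L_1'$, so that $M_0\oplus L'\cong A^h$. Since $\sigma^*M_0\cong M_0$, we have $\sigma^*L'\oplus M_0\cong L'\oplus M_0$, and hence $\sigma^*L'\oplus A^h\cong L'\oplus A^h$. So the pair defined by $L_0'$ and $L_1'\oplus A^h$ has a window structure. Its sum with $M$ is free.
\end{proof}

\subsection{The display group}

Let $(G,\mu)$ be as in \S\ref{Se:Intro-G}, and write $\Fg=\Lie G_{\OOO'}=\bigoplus_{i\le1}\Fg_i$. Fix a basis $v_1,\ldots,v_r$ of $\Fg_1$. Let $P$ and $U$ be the smooth subgroups defined by $\mu$ with Lie algebras $\Fg_{\le0}$ and $\Fg_1$. Multiplication $P\times U\to G_{\OOO'}$ is an open immersion by \cite[Proposition 2.1.8]{CGP}. We grade the coordinate rings so that linear forms on $\Fg_i$ have degree $i$. Then the ring of $P$ lies in degrees $\le0$, and the ring of $U$ is the symmetric algebra on $\Fg_1^\vee$.

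Let $\u A$ be a Henselian frame such that $A$ is an $\OOO'$-algebra and $\sigma$ extends the Frobenius of $\OOO'$. For the frames attached to $\OOO'$-algebras in this paper, such a structure comes from Hensel's lemma. Following \cite{La2}, consider the graded ring
\[
\tilde A=\operatorname{Sym}_A(I)[t]/(t\langle a\rangle-a\mid a\in I),
\]
where $\langle a\rangle$ denotes $a$ in degree $1$ and $\deg t=-1$. We have $\tilde A_{\le0}=A[t]$ and $\tilde A_1=I$. Let $H(\u A)$ be the group of $\GG_m$-equivariant morphisms $\Spec\tilde A\to G_{\OOO'}$.

Such a morphism sends the fixed locus $\Spec A/I$ into $P$. An invariant open set containing the fixed locus is all of $\Spec\tilde A$, because $I$ lies in the Jacobson radical. So the morphism factors through $P\times U$, and
\begin{equation}
\label{Eq:H}
H(\u A)=P(A)\times(\Fg_1\otimes I)
\end{equation}
as sets. The map $\tilde A\to A$ with $t\mapsto1$ therefore identifies $H(\u A)$ with the inverse image of $P(A/I)$ in $G(A)$. The $\sigma$-linear map with $t\mapsto d$ and $\langle a\rangle\mapsto\dot\sigma(a)$ gives a second homomorphism $\sigma\colon H(\u A)\to G(A)$. Let $\DDD_\infty(\u A)$ be the quotient groupoid of $G(A)$ by the action $g\cdot h=h^{-1}g\sigma(h)$.

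\begin{Example}
\label{Ex:GL}
Let $G=\GL_{a+b}$, with $\Fg_1$ the upper right block of size $a\times b$. Then $H(\u A)$ is the automorphism group of the pair $(A^{a+b},I^{\oplus a}\oplus A^b)$, and $\DDD_\infty(\u A)$ is the groupoid of window structures on this pair.
\end{Example}

\subsection{Truncations}
\label{Se:trunc}

For $n<\infty$ let $\OOO_\bullet$ be the \v Cech nerve of the surjection $\OOO\to\OOO/\pi^n$. It is a simplicial ring whose terms are finite free over $\OOO$. Then $\u A\otimes\OOO_\bullet$ is a simplicial Henselian frame, and $A\otimes\OOO_\bullet$ represents $A\dq\pi^n$.

\begin{Defn}
Let $\DDD_n(\u A)$ be the homotopy quotient of $\GGG_n=G(A\otimes\OOO_\bullet)$ by the simplicial group $\HHH_n=H(\u A\otimes\OOO_\bullet)$. For $n\le\infty$, let $\sDisp_n^{G,\mu}$ be the fpqc sheafification of $R\mapsto\DDD_n(\usW(R))$ on $\OOO'$-algebras.
\end{Defn}

\begin{Lemma}
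\label{Le:derived}
There are natural equivalences of spaces
\[
\GGG_n\simeq G(A\dq\pi^n),\qquad
\HHH_n\simeq P(A\dq\pi^n)\times(\Fg_1\otimes I\dq\pi^n).
\]
If $A$ and $I$ are derived $\pi$-complete, then $\DDD_\infty(\u A)\simeq\lim_n\DDD_n(\u A)$.
\end{Lemma}

\begin{proof}
By \eqref{Eq:H}, the first assertion follows once $Y(A\otimes\OOO_\bullet)\to Y(A\dq\pi^n)$ is an equivalence for all smooth affine $Y$. This is clear for $Y=\mathbb A^N$. If $Y$ is \'etale over $\mathbb A^N$, both sides arise from this case by base change along $Y(A/\pi^n)\to(A/\pi^n)^N$, since the surjections $A\otimes\OOO_k\to A/\pi^n$ are Henselian. A general $Y$ is a retract of such a scheme, namely of a neighbourhood of the zero section in the normal bundle of an embedding $Y\subseteq\mathbb A^N$.

In the complete case we get $\lim\GGG_n=G(A)$ and $\lim\HHH_n=H(\u A)$. The maps $\pi_0\HHH_{n+1}\to\pi_0\HHH_n$ are surjective, so the limit of the classifying spaces of the $\HHH_n$ is connected. Hence the limit commutes with the homotopy quotient.
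\end{proof}

\subsection{Deformation lemma}

Let $K\subseteq A$ be an ideal with $\sigma(K)\subseteq K$ and $\dot\sigma(K\cap I)\subseteq K$. Put
\[
\Fh(K)=(\Fg_{\le0}\otimes K)\oplus(\Fg_1\otimes(K\cap I))\subseteq\Fg\otimes K.
\]
Define $\sigma\colon\Fh(K)\to\Fg\otimes K$ as follows. For $v\in\Fg_i$, the element $v\otimes x$ goes to $\sigma(v)\otimes d^{-i}\sigma(x)$ if $i\le0$, and to $\sigma(v)\otimes\dot\sigma(x)$ if $i=1$. For $g\in G(A)$ let
\[
\gamma_g=\Ad(g)\circ\sigma-\id\colon\ \Fh(K)\to\Fg\otimes K.
\]
Suppose that $K^2=0$. Then $\Fg\otimes K$ and $\Fh(K)$ are the kernels of reduction modulo $K$ in $G(A)$ and $H(\u A)$. The group $\Fh(K)$ acts on the coset $(\Fg\otimes K)g$ by translation through $\gamma_g$.

\begin{Defn}
An ideal $K$ as above is \emph{contracting} with respect to a subgroup $\Fs\subseteq K$ if the following hold.
\begin{enumerate}
\item $K^2=0$, $\sigma(K)=0$, and $K=(K\cap I)\oplus\Fs$.
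\item Extend $\dot\sigma$ to $K$ by zero on $\Fs$. Then $K$ is the union of ideals $0=K_{-1}\subseteq K_0\subseteq\cdots$ with $\dot\sigma(K_i)\subseteq K_{i-1}$.
\end{enumerate}
\end{Defn}

\begin{Example}
\label{Ex:contracting}
If $R$ is good and $\Fa$ is small, then $\hat W(\Fa)\subseteq\sW(R)$ is contracting with respect to $[\Fa]$, because $\dot\sigma$ is the left shift on \eqref{Eq:small}.
\end{Example}

The following is a form of Zink's nilpotence argument.

\begin{Lemma}
\label{Le:deform}
Let $K$ be contracting with respect to $\Fs$, and let $g\in G(A)$. Then $\gamma_g$ is injective, and $(x_j)\mapsto\sum v_j\otimes x_j$ is a bijection $\Fs^r\to\coker\gamma_g$. For $n<\infty$, the homotopy fibre of $\DDD_n(\u A)\to\DDD_n(\u A/K)$ over the image of $g$ is the space underlying $\coker(\gamma_g)\dq\pi^n$.
\end{Lemma}

\begin{proof}
We have $\Fg\otimes K=\Fh(K)\oplus\Fs^r$. Extend $\Ad(g)\circ\sigma$ by zero on $\Fs^r$ to an endomorphism $\Phi$ of $\Fg\otimes K$. It maps $\Fg\otimes K_i$ into $\Fg\otimes K_{i-1}$, so $\Phi-\id$ is bijective. This bijection is $\gamma_g$ on $\Fh(K)$ and $-\id$ on $\Fs^r$, which proves the first assertion.

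Reduction modulo $K$ is termwise surjective on the simplicial groups $\GGG_n$ and $\HHH_n$, hence a fibration. The fibre in question is thus the homotopy quotient of $\Fg\otimes K\otimes\OOO_\bullet$ by $\Fh(K)\otimes\OOO_\bullet$, acting through $\gamma_g$. This quotient is $\coker(\gamma_g)\otimes\OOO_\bullet$.
\end{proof}

\section{Comparison of frames}
\label{Se:comparison}

For good $R$ we construct a homomorphism of Henselian frames $\rho\colon\u B(R)\to\usW(R)$ and show that it induces an equivalence on windows. The ideal $J$ of $\u B(R)$ will satisfy $B(R)/J=R$.

\subsection{Equal characteristic}

Let $\OOO=\FF_q[[\pi]]$, and let $\pi_R$ be the image of $\pi$ in $R$. Put $B(R)=R[[z]]$, viewed as an $\OOO$-algebra by $\pi\mapsto z$. Let $\sigma$ raise the coefficients to the $q$-th power. Put $\xi=z-\pi_R$, $J=(\xi)$ and $\dot\sigma(\xi x)=\sigma(x)$. This frame is defined for all $R$.

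The Teichm\"uller map $R\to W(R)$ is an $\FF_q$-algebra homomorphism, as one sees on ghost components. It induces a map $R_\red\to Q(R)$ compatible with Frobenius, which for good $R$ lifts to $Q^\perf(R)$. We obtain $R\to\sW(R)$. By derived completeness we have $\sW(R)=\sW(R)[[z]]/(z-\pi)$, so this map extends to $\rho\colon R[[z]]\to\sW(R)$. It preserves $\sigma$ and $\xi$, hence also $\dot\sigma$.

\subsection{Lubin--Tate frames}
\label{Se:LT}

Let $E$ have characteristic $0$, and let $\OOO_0\subseteq\OOO$ be the maximal unramified subring. Let $\u A$ be either $\usW_{\ZZ_p}(R)$ or $\u W_{\ZZ_p}(R)$, with ideal $I$ and operators $F,\dot F$. The ring $A$ is an $\OOO_0$-algebra by Hensel's lemma.

Choose a primitive $(q-1)$-th root of unity $\zeta\in\OOO_0$. Then $\alpha=\zeta+\pi$ generates $\OOO$ over $\ZZ_p$. Let $\chi$ be its minimal polynomial, and put $\tilde\alpha=\zeta+[\pi]\in A$. We have $\chi(\tilde\alpha)\in I$, and $\dot F(\chi(\tilde\alpha))$ is a unit. Indeed, it suffices to check this for $R=\FF_q$, where it says that $\chi(\zeta)$ has the same valuation as $p$. If $e$ is the ramification index of $E$, then $e$ of the conjugates of $\alpha$ differ from $\zeta$ by a conjugate of $\pi$, and the others differ from $\zeta$ by a unit.

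Let $C=A\otimes_{\ZZ_p}\OOO$, with $F$ and $\dot F$ extended $\OOO$-linearly. Put $\xi_C=1\otimes\alpha-\tilde\alpha\otimes1$. The kernel of $C\to R$ is $J_C=IC+\xi_CC$. The difference quotient of $\chi$ gives $\theta\in C$ with $\theta\xi_C=-\chi(\tilde\alpha)$. So $\theta J_C\subseteq IC$, and we get a frame $\u C$ with ideal $J_C$ by putting
\[
\sigma_C=F,\qquad\dot\sigma_C(x)=\dot F(\theta x)/\dot F(\theta\xi_C).
\]
The idempotents of $\OOO_0\otimes\OOO_0$ give $C=\prod_{i\in\ZZ/f}C_i$, with $F(C_i)\subseteq C_{i+1}$ and $C_0=A\otimes_{\OOO_0}\OOO$. The map $C\to R$ factors through $C_0$. We make $C_0$ a frame by
\[
J=\ker(C_0\to R),\qquad\sigma=F^f,\qquad\dot\sigma=F^{f-1}\dot\sigma_C,\qquad\xi=\pi-[\pi].
\]
Denote this frame by $\u B(R)$ if $A$ is sheared, and by $\u B'(R)$ otherwise. Both are derived $\pi$-complete and Henselian. The frame $\u B'(R)$ is defined for all $\pi$-adically complete $R$.

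Let $u\colon W_{\ZZ_p}(R)\to W(R)$ be Drinfeld's homomorphism of $\OOO_0$-algebras, characterised by $w_n\circ u=w_{fn}$. By \cite[\S1]{Dr1} it satisfies
\[
u([x])=[x],\qquad uF^f=Fu,\qquad u(Vx)=(p/\pi)V(u(F^{f-1}x)).
\]
So $u$ maps $\hat W_{\ZZ_p}(R)$ into $\hat W(R)$. It therefore induces a map of sheared Witt vectors and an $\OOO$-algebra homomorphism $\rho\colon B(R)\to\sW(R)$.

\begin{Lemma}
The map $\rho$ is a homomorphism of frames.
\end{Lemma}

\begin{proof}
It preserves $\sigma$, $\xi$ and the projection to $R$. Hence $\rho\dot\sigma-\dot\sigma\rho$ is killed by $d$. Its component in $Q^\perf(R)$ vanishes, because there $d=\pi$ is a non-zero-divisor. Its component in $W(R)$ comes from the analogous difference for $B'(R)\to W(R)$. To treat that one, we may replace $R$ by a $\pi$-adically complete torsion free algebra which surjects onto it. Then $d=\pi u_0$ is a non-zero-divisor in $W(R)$.
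\end{proof}

\subsection{The comparison theorem}

Let $E$ be arbitrary again, and let $R$ be good.

\begin{Lemma}
\label{Le:B-contracting}
For small $\Fa$, the kernel $K$ of the surjection $B(R)\to B(R/\Fa)$ is contracting with respect to a subgroup $\Fs$ which $\rho$ maps bijectively to $[\Fa]$.
\end{Lemma}

\begin{proof}
In equal characteristic we have $K=\Fa[[z]]$ and $K\cap J=\xi K$, and $\dot\sigma$ vanishes on $\xi K$. We take $\Fs=\Fa$.

In characteristic $0$ we have $K=\hat W_{\ZZ_p}(\Fa)\otimes_{\OOO_0}\OOO$, which has square zero and is killed by $F$. We take $\Fs=[\Fa]\otimes1$ and $K_i=\bigoplus_{j\le i}V^j[\Fa]\otimes\OOO$. In the formula for $\dot\sigma$, multiplication by elements of $C$ preserves the filtration by $j\le i$, the map $\dot F$ lowers it, and $F^{f-1}$ is zero or the identity.
\end{proof}

\begin{Thm}
\label{Th:comparison}
For every good $\OOO'$-algebra $R$ and every $n\le\infty$, the map $\DDD_n(\u B(R))\to\DDD_n(\usW(R))$ is an equivalence.
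\end{Thm}

\begin{proof}
By Lemma \ref{Le:derived} we may assume that $n<\infty$. For a nilpotent ideal $\Fa$ consider the square
\[
\begin{array}{ccc}
\DDD_n(\u B(R))&\longrightarrow&\DDD_n(\usW(R))\\
\downarrow&&\downarrow\\
\DDD_n(\u B(R/\Fa))&\longrightarrow&\DDD_n(\usW(R/\Fa)).
\end{array}
\]
Each component of the lower left space contains the image of some $g\in G(B(R))$. If $\Fa$ is small, Lemmas \ref{Le:deform} and \ref{Le:B-contracting} show that $\rho$ is bijective on $\coker\gamma_g$, and so it is an equivalence on the vertical fibres. Hence the square is homotopy Cartesian for all nilpotent $\Fa$.

Pass to the filtered colimit over $\Fa$, which commutes with $\DDD_n$. The lower arrow is then induced by a homomorphism of Henselian frames with rings $B_\infty\to Q^\perf(R)$. Here $B_\infty$ is $R[[z]]/\bigcup_\Fa\Fa[[z]]$ or $Q^\perf_{\ZZ_p}(R)\otimes_{\OOO_0}\OOO$. Both rings are $\pi$-torsion free with reduction $R_\red$ modulo $\pi$, and both frame ideals are generated by $\pi$. So the homomorphism is bijective modulo $\pi^n$ on the rings and on the ideals. By Lemma \ref{Le:derived}, the lower arrow has become an equivalence. Hence the upper arrow is one.
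\end{proof}

\begin{Cor}
\label{Co:comparison}
For good $R$, the functor $\rho^*\colon\Win(\u B(R))\to\Win(\usW(R))$ is an equivalence of exact categories.
\end{Cor}

\begin{proof}
By Theorem \ref{Th:comparison} and Example \ref{Ex:GL}, the functor is bijective on automorphism groups of free windows, and its essential image contains all free windows. Homomorphisms $v\colon M\to N$ are the lower left blocks of the automorphisms $\left(\begin{smallmatrix}1&0\\v&1\end{smallmatrix}\right)$ of $M\oplus N$. So $\rho^*$ is fully faithful on free windows. Both categories are idempotent complete, and Lemma \ref{Le:summand} shows that $\rho^*$ is an equivalence. By Nakayama's lemma, exactness of a complex of three windows can be tested on the $R$-modules $M_0\otimes R$ and $M_0/M_1$, which $\rho^*$ preserves.
\end{proof}

\section{The Dieudonn\'e equivalence}
\label{Se:equiv}

We relate windows over $\u B(R)$ to $\pi$-divisible modules and deduce Theorem \ref{Th:A}.

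\subsection{Two known classifications}

We use the following results. Both equivalences are compatible with base change.

\begin{Thm}[{Hoff--Lau, \cite[\S\S1.4, 7, 10.3]{HL}}]
\label{Th:HL}
For good $R$, the exact category $\Win(\usW_{\ZZ_p}(R))$ is $\ZZ_p$-linearly equivalent to that of $p$-divisible groups over $R$. The window $\mathbf 1$ corresponds to $\QQ_p/\ZZ_p$, and the Lie algebra is naturally $M_0/M_1$.
\end{Thm}

For odd $p$, our $\dot F$ differs from that of \cite{HL} by a unit. This does not affect the category of windows.

An effective local shtuka over $R$ is a finite projective $R[[z]]$-module $N$ with a linear map $F_N\colon\sigma^*N\to N$ which becomes bijective after inverting $z-\pi_R$.

\begin{Thm}[{Hartl--Singh, \cite[Lemma 2.3, Theorem 8.3]{HS}}]
\label{Th:HS}
Let $\OOO=\FF_q[[\pi]]$. For every $R$, the exact category of effective local shtukas is $\OOO$-linearly anti-equivalent to that of divisible local Anderson modules. The trivial shtuka corresponds to $E/\OOO$. The $R$-module $\coker F_N$ is finite projective, and it is naturally dual to the Lie algebra.
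\end{Thm}

\subsection{Windows with $\OOO$-action}

\begin{Lemma}
\label{Le:fibre}
Let $C$ be a finite free $A$-algebra, and let $N$ be a $C$-module which is finite projective over $A$. Assume that $N\otimes_Ak$ is projective over $C\otimes_Ak$ for the residue field $k$ of every maximal ideal of $A$. Then $N$ is projective over $C$.
\end{Lemma}

\begin{proof}
The module $N$ is finitely presented over $C$, and $N\otimes^{\mathbb L}_C(C\otimes_Ak)=N\otimes_Ak$. So $\operatorname{Tor}_1^C(N,-)$ vanishes on the residue fields of the maximal ideals of $C$.
\end{proof}

\begin{Prop}
\label{Pr:B-BT}
For good $R$ there is an $\OOO$-linear equivalence of exact categories $\Win(\u B(R))\simeq\BT(R)$. It is compatible with base change and sends $\mathbf 1$ to $E/\OOO$.
\end{Prop}

\begin{proof}
In equal characteristic, $M_1$ is finite projective and $M^\sigma=\sigma^*M_1$. A window is thus an injection $M_1\to\sigma^*M_1$ whose cokernel is a projective module over $R[[z]]/\xi=R$. Dually, it is an effective local shtuka with $\xi\coker F_N=0$. Now Theorem \ref{Th:HS} applies, and it does so for every $R$.

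In characteristic $0$ we use the notation of \S\ref{Se:LT}, with $\u A=\usW_{\ZZ_p}(R)$. By Theorem \ref{Th:HL}, $\BT(R)$ is equivalent to the category of $\u A$-windows $M$ with an $\OOO$-action such that $J_CM_0\subseteq M_1$. For such $M$, the $C$-module $M_0$ is projective by Lemma \ref{Le:fibre}. Indeed, the fields $k$ in that lemma are quotients of $R$ and hence perfect. The module $M_0\otimes_AW_{\ZZ_p}(k)$ is torsion free, so it is projective over $W_{\ZZ_p}(k)\otimes\OOO$, which is a product of discrete valuation rings. As $C_0$ is Henselian along $J$, it follows that $(M_0,M_1)$ is a pair over $\u C$.

Conversely, every pair over $\u C$ is a pair over $\u A$. We claim that the two modules $M^\sigma$ agree. Both are quotients of $A\otimes_{F,A}M_1$. The restriction of $\dot\sigma_C$ to $I$ is a constant multiple of $\dot F$, so the relations \eqref{Eq:relations} for $\u C$ imply those for $\u A$. This gives a surjection between two projective $A$-modules, each isomorphic to $F^*M_0$. It is therefore bijective. Hence $\BT(R)\simeq\Win(\u C)$.

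A pair over $\u C$ consists of a pair $N$ over $\u B(R)$ and finite projective $C_i$-modules $P_i$ for $0<i<f$. Put $P_0=N_0$, and let $N'$ be the $C_1$-component of $M^\sigma$, which depends only on $N$. A window structure consists of isomorphisms $N'\cong P_1$ and $F^*P_i\cong P_{i+1}$ for $0<i<f$, with indices taken modulo $f$. Eliminating $P_1,\ldots,P_{f-1}$ leaves a single isomorphism $(F^{f-1})^*N'\cong N_0$. Its source is $N^\sigma$ for the frame $\u B(R)$. So $\Win(\u C)\simeq\Win(\u B(R))$. All these equivalences respect exact sequences and match $\mathbf 1$ with $E/\OOO$.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{Th:A}]
Corollary \ref{Co:comparison} and Proposition \ref{Pr:B-BT} give an exact equivalence $\Win(\usW(R))\simeq\BT(R)$ for good $R$. Since $\BT$ is an fpqc stack, this extends to an equivalence $\sFZ\colon\sDisp\to\BT$, and sheared displays over good rings are plain.

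The remaining assertions are local, so let $R$ be good. Let $X=\sFZ_R(M)$. Full faithfulness gives $TX=\u\Hom(\mathbf 1,M)=\ker(\phi-\id)$. For $y\in M_0$, define a window on $M\oplus\sW(R)e$ by $\phi(e)=e+y$. It is an extension of $\mathbf 1$ by $M$, which splits exactly when $y$ lies in the image of $\phi-\id$. The corresponding extension of $E/\OOO$ by $X$ splits over a $TX$-torsor, and such a torsor is an fpqc covering. So \eqref{Eq:Tate} is exact.

The module $\LT=\sFZ(\mathbf 1^t)$ is defined over $\Spf\OOO$ and has height and dimension $1$, so it is a Lubin--Tate module. By \eqref{Eq:dual}, the Tate module of $\sFZ_R(M^t)$ is $\u\Hom_\OOO(X,\LT)$. This is the Tate module of the Faltings dual \cite{Fa} of $X$ with respect to $\LT$.
\end{proof}

\begin{Prop}
\label{Pr:formal}
Let $R$ be good, let $X=\sFZ_R(M)$, and let $\Fa$ be a nilpotent ideal. Let $\hat M_i\subseteq M_i$ be the kernel of base change to $R/\Fa$. Then
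\[
\ker(X(R)\to X(R/\Fa))\cong\coker(\phi-\id\colon\hat M_1\to\hat M_0).
\]
\end{Prop}

Since $\hat M_0=\hat W(\Fa)\otimes M_0$, the right side is the formula of \cite{Zi,ACZ} for the formal module of the display $M\otimes W(R)$.

\begin{proof}
By \eqref{Eq:Tate} and Proposition \ref{Pr:acyclic}, $R\Gamma(R,X[\pi^n])=[M_1\to M_0]\dq\pi^n$, with $M_1$ in degree $0$. So the kernel is $H^0$ of $[\hat M_1\to\hat M_0]\otimes^{\mathbb L}E/\OOO$. As the $\hat M_i$ are torsion, this is the cokernel.
\end{proof}

\section{Plain sheared displays}
\label{Se:plain}

In this section we prove Theorem \ref{Th:B} and Theorem \ref{Th:C} (4). In equal characteristic we put $\u B'=\u B$.

\subsection{A factorisation}

\begin{Prop}
\label{Pr:factor}
If $E\ne\QQ_p$, then $\rho$ factors into homomorphisms of sheaves of frames $\u B\to\u B'\to\usW$.
\end{Prop}

\begin{proof}
We may assume that $E$ has characteristic $0$. Then $q/\pi$ is divisible by $\pi$. The map $B\to B'$ is an epimorphism of fpqc sheaves by \cite[\S2.2]{HL}, and hence so is the map of frame ideals. It thus suffices to show that $\rho$ kills $N=\ker(B(R)\to B'(R))$ for good $R$.

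We have $N=N_0\otimes_{\OOO_0}\OOO$ with $N_0=\ker(\sW_{\ZZ_p}(R)\to W_{\ZZ_p}(R))$. Both ideals lie in the respective frame ideals and are kernels of frame homomorphisms. So $\dot F$ preserves $N_0$, and $\dot\sigma$ preserves $N$. Moreover, $N_0$ embeds into $Q^\perf_{\ZZ_p}(R)$. Hence $N$ is torsion free, $F=p\dot F$ on $N_0$, and $F^f=\pi\dot\sigma$ on $N$. It follows that
\[
\dot\sigma=(q/\pi)\dot F^f\qquad\text{on }N.
\]
The restriction $\lambda$ of $\rho$ to $N$ therefore satisfies
\[
\lambda=\tilde V\dot\sigma\lambda=\tilde V\lambda\dot\sigma=(q/\pi)\,\tilde V\lambda\dot F^f.
\]
So $\lambda$ is killed by an endomorphism $\id-\pi\Theta$ of $\Hom_\OOO(N,\sW(R))$, with $\Theta$ linear over $\OOO$. This module is derived $\pi$-complete, so the endomorphism is bijective by derived Nakayama. Thus $\lambda=0$.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{Th:B}]
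Let $E\ne\QQ_p$. The surjection $B'(R)\to R$ factors through $\sW(R)$ by Proposition \ref{Pr:factor}, which gives the first assertion.

We next check that descent of windows over $\u B'$ is effective. In equal characteristic this follows from Theorem \ref{Th:HS}. In characteristic $0$, finite projective modules over $W_{\ZZ_p}(-)$ satisfy fpqc descent by \cite[Corollary 34]{Zi}. So $M_0$ descends together with its $\OOO$-action. The descended module becomes projective over $R\otimes_{\OOO_0}\OOO$ by flat descent, and so it is projective over $B'(R)$ by Lemma \ref{Le:fibre}. The quotient $M_0/M_1$ and the isomorphism $M^\sigma\to M_0$ descend as well.

A sheared display over $R$ is given by a descent datum of $\usW$-windows for a good covering of $R$. By Corollary \ref{Co:comparison}, this comes from a descent datum of $\u B$-windows. Its base change to $\u B'$ descends to a window over $\u B'(R)$. By Proposition \ref{Pr:factor}, the base change of that window to $\usW(R)$ is the given sheared display.

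Now let $E=\QQ_p$, and let $k$ be an imperfect field. By \cite[\S2.2]{HL}, the sheaf $W/\hat W$ takes the value $W(k)$ on $k$. Hence $\sW(k)=W(k_0)$ with $k_0=\bigcap_nk^{p^n}$, and this ring does not surject onto $k$. The $p$-divisible group of a plain sheared display over $k$ comes from the perfect field $k_0$, so its connected-\'etale sequence splits. The Kummer extension of $\QQ_p/\ZZ_p$ by $\mu_{p^\infty}$ given by an element of $k\setminus k^p$ does not split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:C} (4)]
By Theorem \ref{Th:comparison} and Proposition \ref{Pr:factor}, every object of $\sDisp_\infty^{G,\mu}(R)$ comes from the fpqc quotient $[G(B')/H(\u B')]$. So it suffices to show that $H(\u B')$-torsors are \'etale locally trivial.

Write $B'=\lim B'_m$, where $B'_m(R)$ is $W_{\ZZ_p,m}(R)\otimes_{\OOO_0}\OOO$ or $R[[z]]/\xi^m$. Then $H(\u B')$ is the limit of the smooth affine groups $H_m=G(B'_m)\times_GP$. The transition maps are smooth and surjective, and their kernels are vector groups modulo $\pi$. Torsors under these kernels are thus trivial over affine schemes. Hence an $H(\u B')$-torsor is trivial as soon as the induced $H_1$-torsor is, and this holds \'etale locally.
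\end{proof}

\section{Algebraicity}
\label{Se:alg}

It remains to prove Theorem \ref{Th:C} (1)--(3). Fix $n<\infty$ and write $\DDD(R)=\DDD_n(\usW(R))$.

We use the auxiliary topology $\tau$ generated by syntomic coverings and by the adjunction of compatible $p$-power roots of a set of elements. Good rings form a basis for $\tau$, and over $\OOO'/\pi$ so do semiperfect rings. If $\Fa\subseteq R$ is nilpotent, each $\tau$-covering of $R/\Fa$ is refined by the reduction of a $\tau$-covering of $R$; see \cite[Tag 00T0]{Stacks}. Let $\XXX=\XXX_n$ be the $\tau$-sheafification of $\DDD$. We will find that $\XXX$ is already an fpqc stack.

\subsection{The special fibre}

Let $R$ be semiperfect with $\pi R=0$, and put $A=\sW(R)$. On $A$ we have $\pi^n=\tilde V^nF^n$, and $F$ is surjective by \eqref{Eq:basic}. Proposition \ref{Pr:basic} gives
\[
A/\pi^n=W_n(R),\qquad A[\pi^n]=\hat W(R[\Fr^n]),
\]
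where $R[\Fr^n]=\{x\in R\mid x^{q^n}=0\}$. Also $I\cong A$ via $\tilde V$. By Lemma \ref{Le:derived}, the sheaves $\pi_0\GGG_n$ and $\pi_0\HHH_n$ on $\OOO'/\pi$-algebras are therefore $G(W_n)$ and $P(W_n)\times W_n^r$. Both are smooth affine schemes of dimension $n\dim G$. The quotient
\[
\Disp_n^{G,\mu}=[\pi_0\GGG_n/\pi_0\HHH_n]
\]
is the stack of \emph{$n$-truncated $(G,\mu)$-displays}; compare \cite{La2}. It is smooth and quasi-compact of dimension $0$, with affine diagonal.

\begin{Prop}
\label{Pr:gerbe}
The morphism $\XXX\otimes\OOO'/\pi\to\Disp_n^{G,\mu}$ is a gerbe banded by a commutative infinitesimal finite locally free group of order $q^{nr}$. Its source is a smooth quasi-compact algebraic stack of dimension $0$ with affine diagonal.
\end{Prop}

\begin{proof}
Locally, a point of $\Disp_n^{G,\mu}$ comes from some $g\in G(A)$, with $R$ and $A$ as above. The two face maps on $A\otimes\OOO_1$ have as common kernel an ideal of square zero isomorphic to $A[\pi^n]$. Hence $\pi_1\GGG_n=\Fg\otimes A[\pi^n]$ and $\pi_1\HHH_n=\Fh(A[\pi^n])$, and the orbit map of $g$ induces $\gamma_g$ between these groups. So the fibre of our morphism is connected, its $\pi_1$ is the cokernel of $\gamma_g$ on $\Fh(\hat W(R[\Fr^n]))$, and its $\pi_2$ is the kernel.

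We compute these as in \cite[Theorem 81]{Zi}. For a nil $R$-algebra $N$ consider
\[
\gamma_g\colon\Fh(\hat W(N))\to\Fg\otimes\hat W(N),
\]
and let $Z(N)$ be its cokernel. We claim that $\gamma_g$ is injective and that $(x_j)\mapsto\sum v_j\otimes[x_j]$ is a bijection $N^{r}\to Z(N)$. If $N$ has square zero, this is Lemma \ref{Le:deform} for the ring $R\oplus N$. Source and target of $\gamma_g$ are exact in $N$. So the claim follows for nilpotent $N$ by induction along the powers of $N$, and for nil $N$ by a colimit.

Thus $Z$ is a commutative formal Lie group of dimension $r$. The fibre has trivial $\pi_2$, and its $\pi_1$ is the kernel of $\Fr^n$ on $Z$. Being commutative, these groups descend to a band $D$ with the stated properties.

Torsors under $D$ are syntomic, so our $\tau$-gerbe is locally the usual classifying stack of $D$. In particular it is an fpqc gerbe. The fppf cohomology of a commutative finite locally free group satisfies fpqc descent by \cite[Theorem 5.5.2]{CS}, so the gerbe is fppf locally neutral. It is therefore algebraic, and smooth over $\Disp_n^{G,\mu}$ with finite relative diagonal.
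\end{proof}

\subsection{Deformations}

For a small surjection $R'\to R$ and $x\in\XXX(R)$, let $\Def_x(R')$ be the homotopy fibre of $\XXX(R')\to\XXX(R)$ over $x$.

\begin{Lemma}
\label{Le:Def}
Let $\Fa$ be the kernel of $R'\to R$, and assume that $x$ is the image of $g\in G(\sW(R'))$. Then $\Def_x(R')\simeq\Fa^{\oplus r}\dq\pi^n$, naturally in $(R'\to R,g)$. If $R$ is good, this space is also the fibre of $\DDD(R')\to\DDD(R)$.
\end{Lemma}

\begin{proof}
On flat $R'$-algebras $S$, consider the map of presheaves $\DDD(S)\to\DDD(S/\Fa S)$. Since coverings lift, its sheafification is $\XXX(S)\to\XXX(S/\Fa S)$. For good $S$, its fibre is $(\Fa\otimes S)^{\oplus r}\dq\pi^n$ by Example \ref{Ex:contracting} and Lemma \ref{Le:deform}. This is already a sheaf, and sheafification preserves fibres.
\end{proof}

Say that a sheaf satisfies (RS) if it preserves fibre products of rings $R\times_SS'$ in which $S'\to S$ is small. This is a form of the Rim--Schlessinger condition. For a small surjection $R'\to R$ with kernel $\Fa$, put $R_0=R/\pi$. Then
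\[
R'\times_RR'\cong R'\times_{R_0}(R_0\oplus\Fa).
\]
Under (RS), the space $\Def_x(R')$ is therefore empty or a torsor under $T_x(\Fa)=\Def_x(R_0\oplus\Fa)$. The latter depends only on the special fibre of the sheaf. Its homotopy groups are $R_0$-modules by functoriality in $\Fa$.

\begin{Lemma}
\label{Le:RS}
The sheaf $\XXX$ satisfies (RS) and is formally smooth. The morphism $\XXX_{n+1}\to\XXX_n$ is formally smooth.
\end{Lemma}

\begin{proof}
Let $R'=R\times_SS'$ and $x\in\XXX(R)$. We must show that $\Def_x(R')\to\Def_x(S')$ is an equivalence. This can be checked $\tau$-locally on $R'$, so we may assume that $x$ comes from $G(\sW(R'))$. The two surjections have the same kernel, and Lemma \ref{Le:Def} applies.

Now let $R'\to R$ be small with kernel $\Fa$. On flat $R'$-algebras $S$, the sheaf $\Def_x(S)$ is locally non-empty, and hence a torsor under $T_x(\Fa\otimes S)$. By Lemma \ref{Le:Def}, the homotopy sheaves of the latter are quasi-coherent and vanish above degree $1$. They have no higher cohomology, so the torsor has a section. Similarly, $\XXX_{n+1}\to\XXX_n$ is bijective on $\pi_0T_x(\Fa)$, because locally this group is $\Fa^{\oplus r}$ on both sides.
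\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{Th:C} (1)--(3)]
Consider a morphism between formally smooth sheaves which satisfy (RS). If its special fibre is formally smooth, or formally \'etale, then so is the morphism itself. Indeed, once a lift is chosen, the map on the spaces $\Def_x$ is identified with the map on the spaces $T_x$.

By Proposition \ref{Pr:gerbe} there is a smooth surjection $Y_0\to\XXX\otimes\OOO'/\pi$ with $Y_0$ affine. Lift $Y_0$ to a smooth affine formal scheme $Y$ over $\Spf\OOO'$. By Lemma \ref{Le:RS} the surjection lifts to $Y\to\XXX$. This map is formally smooth by the previous paragraph, and hence it has sections \'etale locally.

The sheaf $Y\times_\XXX Y$ is then formally smooth and satisfies (RS), and its special fibre is a smooth affine scheme. Lift that scheme to a smooth affine formal scheme $Y'$ with a map $Y'\to Y\times_\XXX Y$. This map is formally \'etale and an isomorphism modulo $\pi$, so it is an isomorphism. Thus $\XXX$ is the quotient of the smooth affine groupoid $Y'\rightrightarrows Y$. An algebraic stack with affine diagonal is an fpqc stack by \cite[Tag 0GRH]{Stacks}, so $\XXX=\sDisp_n^{G,\mu}$. This proves (1) and (2). The truncation morphisms are surjective by construction and smooth by Lemma \ref{Le:RS}.

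It remains to compute the limit. Good rings over which every \'etale covering splits form a basis of the fpqc topology. By Lemma \ref{Le:derived}, it suffices to show that $\DDD(R)\to\XXX(R)$ is an equivalence for such $R$. The map is fully faithful, because $\GGG_n$ and $\HHH_n$ are sheaves on good rings by Proposition \ref{Pr:acyclic} and Lemma \ref{Le:derived}.

Let $x\in\XXX(R)$. Its image in $\Disp_n^{G,\mu}(R_\red)$ comes from an element of $G(W_n(R_\red))$, which lifts to some $g\in G(\sW(R))$. Torsors under infinitesimal groups over the perfect ring $R_\red$ are trivial, so $x$ and $g$ are isomorphic over $R_\red$. By finite presentation, they are isomorphic over $R/\Fa$ for some nilpotent ideal $\Fa$. Repeated use of the last assertion of Lemma \ref{Le:Def} shows that $x$ comes from $\DDD(R)$.
\end{proof}

\end{document}
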